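\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ddiv}{\operatorname{div}^2}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cof}{\operatorname{cof}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[The Monge-Amp\`ere equation in dimensions $d\geq 3$]
{Flexibility of the Monge-Amp\`ere equation in dimensions $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS classification: 35J96, 35D30, 32W20}

\begin{abstract}
We prove that, in every dimension $d\geq 3$, distributional $\CC^{1,\alpha}$ solutions of $\det\nabla^2v=f$ are dense in $\CC^1$ whenever $1-\frac2d<\alpha<\frac{d-1}{d+1}$. The lower bound is the one needed to define the determinant. In this range the equation $\det\nabla^2v=1$ has non-convex solutions that equal $|x|^2/2$ outside a ball. For $\alpha>\frac{d}{d+1}$ both statements fail. The density theorem also holds for the real and complex $k$-Hessian equations with $k\geq 3$, including the complex Monge-Amp\`ere equation, in the range $1-\frac2k<\alpha<\frac{k-1}{k+1}$. The earlier flexibility results known to us concern operators that are quadratic in the Hessian.
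\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

The subject of this paper is the scalar Monge-Amp\`ere equation:
\begin{equation}\label{MA}
\det\nabla^2v=f\quad\mbox{ in }\;\omega\subset\R^d,
\end{equation}
when $d\geq 3$ and $v$ is not required to be convex. Its left hand side is a well defined distribution for $v\in\CC^{1,\alpha}$ with $\alpha>1-2/d$. We show that (\ref{MA}) is {\em flexible} up to the exponent $(d-1)/(d+1)$.

The proof applies to a whole class of operators. Let $F(H)$ be a real linear combination of minors of orders $0,\ldots,k$ of the matrix $H\in\R^{d\times d}$, and let $F_k$ collect the minors of order $k$. Write $DF$ for the symmetric part of the gradient of $F$, and $\Pi$ for the orthogonal projection onto $\mathrm{span}\{e_1,\ldots,e_k\}$. We call $F$ {\em admissible of degree $k$} if:
\begin{equation}\label{adm}
3\leq k\leq d\quad\mbox{ and the matrix }\; DF_k(\Pi)\;\mbox{ is definite.}
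\end{equation}
For $v\in\CC^{1,\alpha}$ with $\alpha>1-2/k$, the distribution $F(\nabla^2v)$ is the limit of the same expression evaluated on mollifications of $v$, see Lemma \ref{lem_weak}. Our main result is:

\begin{theorem}\label{th_final}
Let $F$ be admissible of degree $k$ and let $\omega\subset\R^d$ be open and bounded. Let $f=f(x,z,\xi):\omega\times\R\times\R^d\to\R$ be measurable in $x$ and Lipschitz in $(z,\xi)$ on bounded sets, uniformly in $x$. Assume that $f(\cdot,0,0)\in L^p(\omega)$ with $p=\frac{d(k+1)}{2k}$. Fix exponents:
\begin{equation}\label{range}
0<\gamma<1-\frac2k<\alpha<\frac{k-1}{k+1}.
\end{equation}
Then, for every $v\in\CC^\infty(\R^d)$ and $\epsilon>0$, there is $\tilde v\in\CC^{1,\alpha}(\bar\omega)$ such that:
$$\|\tilde v-v\|_{1,\gamma}\leq\epsilon\qquad\mbox{and}\qquad F(\nabla^2\tilde v)=f(x,\tilde v,\nabla\tilde v)\quad\mbox{ in }\;\mathcal{D}'(\omega).$$
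\end{theorem}

\smallskip

\noindent In particular, the solutions are dense in $\CC^0(\bar\omega)$ and in $\CC^1(\bar\omega)$. The bound on $\gamma$ cannot be raised: for $\gamma>1-2/k$ the set of solutions is closed in $\CC^{1,\gamma}$, by Lemma \ref{lem_weak}. The theorem covers the following equations.
\begin{itemize}
\item[(a)] {\em The equation (\ref{MA})}, where $k=d$ and $DF(\Pi)=\Id$. The right hand side may be any $f\in L^{(d+1)/2}(\omega)$, of any sign. It may also be $\kappa(x)(1+|\nabla v|^2)^{(d+2)/2}$ with $\kappa\in L^\infty(\omega)$, which prescribes the Gauss curvature of the graph of $v$.
\item[(b)] {\em The $k$-Hessian equation} $\sigma_k(\nabla^2v)=f$, for $3\leq k\leq d$. Here $DF(\Pi)$ is diagonal, with entries $1$ and $k$.
\item[(c)] {\em The complex Hessian equation} $\sigma_k(\partial\bar\partial v)=f$ in $\mathbb{C}^m$, for $3\leq k\leq m$. The case $k=m$ is the complex Monge-Amp\`ere equation. By the Cauchy-Binet formula the operator is a combination of minors of the real Hessian. In coordinates $z_j=x_j+ix_{m+j}$, its linearization at $\Pi$ is $\sum_jc_j\partial_{z_j}\partial_{\bar z_j}$ with all $c_j>0$.
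\item[(d)] {\em The special Lagrangian equation} in the polynomial form $\mathrm{Im}\big(e^{-i\vartheta}\det(\Id+i\nabla^2v)\big)=0$, whenever its degree, which is $d$ or $d-1$, is at least $3$.
\end{itemize}

\smallskip

\noindent For the determinant, the construction can be confined to a compact set:

\begin{theorem}\label{th_compact}
Let $d\geq 3$ and let $\gamma,\alpha$ satisfy (\ref{range}) with $k=d$. Let $\omega\subset\R^d$ be open and bounded, $u\in\CC^\infty(\R^d)$, $\varphi\in\CC_c^\infty(\omega)$ and $\epsilon>0$. Then there is $v\in\CC^{1,\alpha}(\R^d)$, compactly supported in $\omega$, with:
$$\|v-\varphi\|_{1,\gamma}\leq\epsilon\qquad\mbox{and}\qquad\det\nabla^2(u+v)=\det\nabla^2u\quad\mbox{ in }\;\mathcal{D}'(\R^d).$$
\end{theorem}

\noindent Taking $u=0$ gives nonzero compactly supported solutions of $\det\nabla^2v=0$. Taking $u=|x|^2/2$ gives non-convex entire solutions of $\det\nabla^2v=1$ that equal $|x|^2/2$ outside a ball. The next theorem shows that some upper bound on $\alpha$ is necessary.

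\begin{theorem}\label{th_rigid}
Let $\alpha>\frac{d}{d+1}$ and let $v\in\CC^{1,\alpha}_{loc}(\omega)$ solve (\ref{MA}), where $f\in L^1_{loc}(\omega)$ is positive almost everywhere. Then:
\begin{equation}\label{area}
|\nabla v(K)|\leq\int_Kf\qquad\mbox{ for every compact }\;K\subset\omega.
\end{equation}
Consequently, such solutions are not dense in $\CC^0$. If moreover $\omega=\R^d$, $f=1$ and $v=|x|^2/2$ outside a compact set, then $v=|x|^2/2$ everywhere.
\end{theorem}

\noindent The critical exponent for (\ref{MA}) therefore lies between $1-\frac{2}{d+1}$ and $1-\frac{1}{d+1}$. We do not determine it. Putting $d=2$ in these formulas returns the familiar values $1/3$ and $2/3$.

\medskip

\subsection{Comparison with the literature}
Convex integration for (\ref{MA}) in the plane began with Lewicka and Pakzad \cite{LP}, who proved density in $\CC^0$ for $\alpha<1/7$ and rigidity for $\alpha>2/3$. The flexible range was extended to $\alpha<1/5$ by Cao and Sz\'ekelyhidi \cite{CS}, and to $\alpha<1/3$ by Cao, Hirsch and Inauen \cite{CHI}. All these proofs write the determinant as $-\frac12\mathrm{curl}\,\mathrm{curl}(\nabla v\otimes\nabla v)$. This reduces the equation to a first order quadratic system, close to the one for isometric immersions studied in \cite{CDS}.

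\medskip

\noindent The extensions to higher dimensions have kept this quadratic structure. Li and Qiu \cite{LQ} treated the $2$-Hessian equation. Lewicka \cite{Lew} introduced the Monge-Amp\`ere system, whose entries are sums of $2\times2$ minors. Its flexibility up to $\CC^{1,1}$ was obtained by Inauen and Lewicka \cite{IL} in dimension and codimension two, and by Cao, Hirsch, Inauen and Lewicka \cite{CHIL} in codimension $(d^2-d+2)/2$. For the related recent progress on isometric immersions see \cite{CHI2, In, LL, IL2}. None of these works applies to (\ref{MA}) when $d\geq3$, and we know of no earlier density theorem, at any exponent $\alpha>1-2/k$, for distributional solutions of a Hessian equation of degree $k\geq3$.

\medskip

\noindent Baer and Jerison \cite{BJ}, following the work of Brezis and Nguyen \cite{BN} on Jacobians, showed that $1-2/d$ is the threshold for continuity of the Hessian determinant. The counterexamples in these papers oscillate in $d-1$ variables and vary slowly in the remaining one. Our building blocks have the same form. The number $1-2/d$ is also the H\"older exponent of the gradient in Pogorelov's example. Above it, {\em convex} $\CC^{1,\alpha}$ solutions with smooth positive $f$ are smooth \cite{Urb, Caf}. Theorem \ref{th_compact} shows that this fails without convexity.

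\medskip

\noindent Theorem \ref{th_rigid} rests on a degree formula for H\"older maps, which is not new. We adapt the two-dimensional argument of \cite{CDS, LP}; see \cite{LS, HMS} for higher dimensional versions of the formula.

\medskip

\subsection{Overview of the strategy of proofs}
We work on the torus $\T^d=\R^d/\Z^d$. Fix $u\in\CC^\infty(\T^d)$ and set:
$$\FF(v)\doteq F(\nabla^2u+\nabla^2v)-F(\nabla^2u),\qquad\beta\doteq\frac{2}{k+1}.$$
For a matrix field $R$ we write $\ddiv R=\sum_{i,j}\partial_i\partial_jR_{ij}$. A pair $v\in\CC^2(\T^d)$, $R\in\CC^0(\T^d,\R^{d\times d}_\sym)$ is a {\em subsolution} for the field $A$, with {\em defect} $R$, if:
\begin{equation}\label{sub}
\FF(v)+\ddiv R=\ddiv A\quad\mbox{ in }\;\mathcal{D}'(\T^d).
\end{equation}
Theorems \ref{th_final} and \ref{th_compact} are obtained by iterating the following {\em stage}.

\begin{theorem}\label{thm_stage}
Let $F$ be admissible of degree $k$, and let $(v,R)$ be a subsolution for $A\in\CC^{0,\beta}(\T^d,\R^{d\times d}_\sym)$. Let the positive numbers $\delta,M,\sigma$ satisfy:
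$$\delta\geq\|R\|_0,\qquad M\geq\max\{\|\nabla^2v\|_0,1\},\qquad\sigma\geq1,\qquad\ell\doteq\frac{\delta^{1/2}}{M^{k/2}}\leq1,$$
and denote $\Theta\doteq1+|\log\ell|$. Then there is a subsolution $(\tilde v,\tilde R)$ for $A$ such that:
\begin{align}
&\|\tilde v-v\|_1\leq C\Theta M\ell,\label{A1}\\
&\|\nabla^2\tilde v\|_0\leq C\Theta\sigma M,\label{A2}\\
&\|\tilde R\|_0\leq C\Big(\frac{\Theta\delta}{\sigma}+\|A\|_{0,\beta}\,\ell^\beta\Big),\label{A3}
\end{align}
where $C$ depends only on $F$ and $u$. If $F=\det$, $A=0$, and $v,R$ are supported in a closed set $E$, then $\tilde v,\tilde R$ are supported within distance $4\ell$ of $E$.
\end{theorem}

\smallskip

\noindent The construction has a parallel in \cite{CHIL}. There, a {\em primitive defect} is given a codimension of its own, in which the map only oscillates in the direction belonging to that defect. Such defects can then be cancelled together, at a single frequency. Moreover, the largest errors oscillate only in the assigned direction, and integration by parts reduces them without leaving a remainder of the original size.

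\medskip

\noindent A scalar equation has no codimensions to distribute, so we distribute space. The primitive defects are now $r_iP_i$, where the constant matrix $P_i$ annihilates a subspace $N_i$ of dimension $k-1$. Each receives its own family of thin tubes parallel to $N_i^\perp$, inside which the perturbation oscillates only along $N_i$. Because $k\geq3$, the tubes can be made disjoint, in the manner of the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. Within a tube, the term of degree $k$ in the perturbation is to leading order a scalar multiple of $P_i$. Its mean cancels $r_iP_i$. Its oscillation runs along the kernel of $P_i$, and is removed by Lemma \ref{lem_IBP}.

One part of \cite{CHIL} has no counterpart in our setting. There, each direction keeps its codimension through many rounds, and this yields all exponents below $1$. Here the new defect oscillates across the tube, so the next stage must place tubes of other directions inside it. Their interaction with the existing Hessian is the term $\delta/\sigma$ in (\ref{A3}). By Theorem \ref{th_rigid}, some loss of this kind is unavoidable.

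\medskip

\noindent Ignoring constants and logarithms, after $q$ stages we have $M\sim\sigma^q$ and $\delta\sim\sigma^{-q}$. The increment then has size $\sigma^{-q(k-1)/2}$ in $\CC^1$ and $\sigma^q$ in $\CC^2$. Interpolation gives convergence in $\CC^{1,\alpha}$ for:
$$\alpha<(1-\alpha)\frac{k-1}{2},\qquad\mbox{that is}\qquad\alpha<\frac{k-1}{k+1}.$$
This number is the analogue of Onsager's exponent. Indeed, Lemma \ref{lem_weak} bounds the energy flux $\int_{\T^d}v_\ell\big(F(\nabla^2v)-F(\nabla^2v_\ell)\big)$ of the mollifications $v_\ell$ by $C\ell^{(k+1)\alpha-(k-1)}$.

\medskip

\subsection{Organization of the paper and notation}
Section \ref{sec_prep} contains the auxiliary lemmas and Section \ref{sec_stage} the proof of Theorem \ref{thm_stage}. In Section \ref{sec_NK} we iterate the stage and deduce Theorems \ref{th_final} and \ref{th_compact}. Section \ref{sec_rigid} proves Theorem \ref{th_rigid}.

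\medskip

\noindent The norms of $\CC^m$ and $\CC^{m,\alpha}$ are $\|\cdot\|_m$ and $\|\cdot\|_{m,\alpha}$. Function spaces on $\bar\omega$ consist of restrictions of functions on $\R^d$. We write $\nabla^{(s)}g$ for the table of derivatives of order $s$, and $X:Y=\sum_{i,j}X_{ij}Y_{ij}$. The orthogonal projection onto a subspace $N$ is $\Pi_N$. Lebesgue measure is $|\cdot|$, and $E_r$ is the closed $r$-neighbourhood of a set $E$. The value of the constant $C$ may vary between occurrences.

\section{The preparatory statements}\label{sec_prep}

Fix a nonnegative radial $\phi\in\CC_c^\infty(B(0,1))$ with $\int\phi=1$. For $\ell\in(0,1]$, let $g_\ell$ be the convolution of $g$ with $\ell^{-d}\phi(\cdot/\ell)$.

\begin{lemma}\label{lem_moll}
For $s\geq0$ and $\alpha\in(0,1]$ there holds:
\begin{align*}
&\|\nabla^{(s)}g_\ell\|_0\leq C\ell^{-s}\|g\|_0,&&\|\nabla^{(s+1)}g_\ell\|_0\leq C\ell^{\alpha-1-s}\|g\|_{0,\alpha},\\
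&\|g-g_\ell\|_0\leq C\ell^\alpha\|g\|_{0,\alpha},&&\|g-g_\ell\|_0\leq C\ell^{1+\alpha}[\nabla g]_\alpha,
\end{align*}
where $[\cdot]_\alpha$ is the H\"older seminorm. Moreover, for $g\in\CC^2$:
\begin{equation}\label{S}
g_\ell-g=\ddiv\mathcal{S}_\ell g,\quad\mbox{where}\quad\mathcal{S}_\ell g(x)\doteq\ell^2\int_{\R^d}\int_0^1(1-t)\phi(y)\,g(x-t\ell y)\,y\otimes y\;\mathrm{d}t\,\mathrm{d}y.
\end{equation}
In particular $\|\nabla^{(s)}\mathcal{S}_\ell g\|_0\leq C\ell^2\|\nabla^{(s)}g\|_0$ and $\supp\mathcal{S}_\ell g\subset(\supp g)_\ell$.
\end{lemma}
\begin{proof}
The four estimates are standard. For (\ref{S}), integrate the second order Taylor formula for $g(x-\ell y)$ against $\phi(y)$. The linear term drops out because $\phi$ is even.
\end{proof}

\medskip

\noindent We next record the divergence structure of $F$, and use it to define $F(\nabla^2v)$.

\begin{lemma}\label{lem_weak}
Let $F$ be a linear combination of minors of orders at most $k$.
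\begin{itemize}
\item[(i)] For all $v,w\in\CC^2$ there holds:
\begin{equation}\label{diff}
F(\nabla^2v+\nabla^2w)-F(\nabla^2v)=\ddiv\Big(w\int_0^1DF(\nabla^2v+t\nabla^2w)\,\mathrm{d}t\Big).
\end{equation}
\item[(ii)] Let $v\in\CC^{1,\alpha}(\R^d)$ with $1-2/k<\alpha\leq1$. Then $F(\nabla^2v_\ell)$ has a distributional limit $F(\nabla^2v)$ as $\ell\to0$, and:
\begin{equation}\label{Gl}
F(\nabla^2v)-F(\nabla^2v_\ell)=\ddiv G^\ell\quad\mbox{with}\quad\|G^\ell\|_0\leq C(1+\|v\|_{1,\alpha})^k\,\ell^{k\alpha-k+2}.
\end{equation}
This definition is local and agrees with the classical one on $\CC^2$. The map $v\mapsto F(\nabla^2v)$ is continuous from $\CC^{1,\alpha}$ to distributions.
\end{itemize}
\end{lemma}
\begin{proof}
By approximation, we may take $v,w$ smooth in (i). The minor of $\nabla^2v$ with rows $I$ and columns $J$ is the Jacobian of $(\partial_iv)_{i\in I}$ in the variables $(x_j)_{j\in J}$. It is also the Jacobian obtained by exchanging $I$ and $J$. By Piola's identity, its gradient is therefore divergence free in both indices. Hence $DF(\nabla^2v):\nabla^2w=\ddiv\big(w\,DF(\nabla^2v)\big)$. Applying this to $v+tw$ and integrating in $t$ gives (\ref{diff}).

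For (ii), let $\ell/2\leq\ell'\leq\ell$. By Lemma \ref{lem_moll}, we have $\|v_{\ell'}-v_\ell\|_0\leq C\ell^{1+\alpha}\|v\|_{1,\alpha}$, and the Hessians of both mollifications are bounded by $C\ell^{\alpha-1}\|v\|_{1,\alpha}$. Since $|DF(H)|\leq C(1+|H|)^{k-1}$, formula (\ref{diff}) writes $F(\nabla^2v_{\ell'})-F(\nabla^2v_\ell)$ as $\ddiv$ of a field bounded by:
$$C(1+\|v\|_{1,\alpha})^k\,\ell^{1+\alpha+(k-1)(\alpha-1)}=C(1+\|v\|_{1,\alpha})^k\,\ell^{k\alpha-k+2}.$$
The exponent is positive, so summing over dyadic scales proves convergence and (\ref{Gl}). Locality and consistency on $\CC^2$ are clear. Continuity holds because (\ref{Gl}) is uniform on bounded sets, and $v\mapsto F(\nabla^2v_\ell)$ is continuous for each fixed $\ell$.
\end{proof}

\medskip

\noindent From now on $F$ is admissible of degree $k$. The next lemma identifies the {\em primitive matrices} of our problem.

\begin{lemma}\label{lem_prim}
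Let $N\subset\R^d$ be a subspace of dimension $k-1$, and set $P_N\doteq DF_k(\Pi_N)$.
\begin{itemize}
\item[(i)] If $H$ is symmetric with range in $N$, then $DF_k(H)=\det(H|_N)\,P_N$.
\item[(ii)] $P_N\,\xi=0$ for all $\xi\in N$.
\item[(iii)] If $N_i=\mathrm{span}\{e_j;\;j\leq k,\,j\neq i\}$, then $\sum_{i=1}^kP_{N_i}=DF_k(\Pi)$.
\end{itemize}
\end{lemma}
\begin{proof}
The entries of $DF_k(H)$ are fixed linear combinations of the minors of $H$ of order $k-1$. Write $H=\Xi B\,\Xi^T$, where the columns of $\Xi$ form an orthonormal basis of $N$. Each such minor of $H$ equals $\det B$ times the corresponding minor of $\Xi\,\Xi^T=\Pi_N$, which gives (i). Likewise, each minor of order $k-1$ of $\Pi$ is the sum of the corresponding minors of the matrices $\Pi_{N_i}$, which gives (iii).

For (ii), let $\eta\in\R^d$. The matrices $\Pi_N+t\,\xi\otimes\eta$ and $\Pi_N+t\,\eta\otimes\xi$ have rank at most $k-1$, so $F_k$ vanishes on them. Differentiating at $t=0$ and adding yields $\langle P_N\xi,\eta\rangle=0$.
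\end{proof}

\medskip

\noindent The cross-sections of the tubes will carry the following profiles.

\begin{lemma}\label{lem_profile}
If $m\geq2$, then $J(W)\doteq\int_{\R^m}W\det\nabla^2W$ takes both signs on $\CC_c^\infty(\R^m)$.
\end{lemma}
\begin{proof}
Take $W(y,t)=U(y)b(t)$ with $y\in\R^{m-1}$, where $b\in\CC_c^\infty(\R)$ is nonnegative and nonzero. Expanding the bordered determinant, we get:
$$W\det\nabla^2W=b^mb''\,U^2\det\nabla^2U-b^{m-1}(b')^2\,U\big\langle(\cof\nabla^2U)\nabla U,\nabla U\big\rangle.$$
Integration by parts, with Piola's identity, gives:
$$\int b^mb''=-m\int b^{m-1}(b')^2,\qquad\int U\big\langle(\cof\nabla^2U)\nabla U,\nabla U\big\rangle=-\frac{m-1}{2}\int U^2\det\nabla^2U.$$
Consequently:
$$J(W)=-\frac{m+1}{2}\int b^{m-1}(b')^2\cdot\int U^2\det\nabla^2U.$$
Now let $U(y)=a(|y|)$ with $a\in\CC_c^\infty(0,\infty)$. Then $\det\nabla^2U=a''(a'/r)^{m-2}$, and one more integration by parts shows that:
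$$\int_{\R^{m-1}}U^2\det\nabla^2U=-\frac{2\,\mathcal{H}^{m-2}(S^{m-2})}{m-1}\int_0^\infty a\,(a')^m\,\mathrm{d}r.$$
So $J(W)$ has the sign of $\int a(a')^m$. For even $m$, both signs occur by taking $\pm a$ with $a\geq0$. For odd $m$, let $a$ increase from $0$ to $1$ over an interval of length $L_1$, and then decrease to $0$ over an interval of length $L_2$ along the reflected and rescaled graph. Then $\int a(a')^m=c\,(L_1^{1-m}-L_2^{1-m})$ with $c>0$, and both signs occur because $m\geq3$.
\end{proof}

\medskip

\noindent We now assign the tubes to the primitive matrices and decompose the defect.

\begin{lemma}\label{lem_tubes}
There are subspaces $N_1,\ldots,N_I$ of dimension $k-1$ and functions $W_i^\pm\in\CC^\infty(\T^d)$ such that, with $P_i\doteq P_{N_i}$, the following holds.
\begin{itemize}
\item[(i)] The $2I$ functions $W_i^\pm$ have pairwise disjoint supports, and $W_i^\pm$ is invariant under translations by $N_i^\perp$.
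\item[(ii)] $\frac1kW_i^\pm DF_k(\nabla^2W_i^\pm)=g_i^\pm P_i$, where $g_i^\pm$ is smooth, invariant under $N_i^\perp$, and has mean $\pm1$.
\item[(iii)] For every $R\in\CC^\infty(\T^d,\R^{d\times d}_\sym)$ there are $r_1,\ldots,r_I\in\CC^\infty(\T^d)$ with $\ddiv R=\ddiv\sum_ir_iP_i$, such that for all $\ell\in(0,1]$ and $s\geq0$:
\begin{equation}\label{log}
\|\nabla^{(s)}r_i\|_0\leq C\Big((1+|\log\ell|)\|\nabla^{(s)}R\|_0+\ell\,\|\nabla^{(s+1)}R\|_0\Big).
\end{equation}
If $F=\det$, then also $\supp r_i\subset\supp R$.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf 1.} We first choose the subspaces $N_i$, together with $2I$ pairwise disjoint closed affine subtori $T_i^\pm$ parallel to $N_i^\perp$, and we verify (iii).

Suppose that $F=\det$. Let $\zeta_1,\ldots,\zeta_I$ list the unit vectors $(e_j+e_l)/|e_j+e_l|$ with $j\leq l$, and let $N_i=\zeta_i^\perp$. The matrices $P_i=\cof\Pi_{N_i}=\zeta_i\otimes\zeta_i$ form a basis of $\R^{d\times d}_\sym$, so (iii) holds with $r_i$ the coordinates of $R$ in this basis. Each $\zeta_i$ generates a closed geodesic of $\T^d$. Two translates of such geodesics meet only if their relative shift lies in a subtorus of dimension at most $2$. As $d\geq3$, generic translates $T_i^\pm$ are pairwise disjoint.

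For any other $F$, let $I=k$ and take $N_i$ from Lemma \ref{lem_prim}(iii). Choose $2k$ distinct points $t_i^\pm\in\R/\Z$ and set:
$$T_i^\pm=\big\{x\in\T^d;\;x_j=t_i^\pm\;\mbox{ for all }\;j\leq k,\;j\neq i\big\}.$$
Since $k\geq3$, any two of these subtori prescribe different values of some common coordinate, so they are disjoint. By (\ref{adm}), the operator $L=DF_k(\Pi):\nabla^2$ is elliptic. We let every $r_i$ be the mean zero solution $r$ of $Lr=\ddiv R$. Then $\ddiv\sum_irP_i=Lr$ by Lemma \ref{lem_prim}(iii). The map $R\mapsto r$ is a Fourier multiplier whose symbol is smooth away from the origin and homogeneous of degree zero. It is thus bounded in the supremum norm on each Littlewood-Paley block, uniformly in the block. The block of $\nabla^{(s)}R$ at frequency $2^j$ is bounded by $C\min\{\|\nabla^{(s)}R\|_0,\,2^{-j}\|\nabla^{(s+1)}R\|_0\}$. Summing in $j$, with the first bound used for $2^j\leq1/\ell$, gives (\ref{log}).

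\smallskip

{\bf 2.} For small $\rho>0$, the $\rho$-neighbourhoods of the subtori $T_i^\pm$ are pairwise disjoint, and each is the product of $T_i^\pm$ with a ball in $N_i$. By Lemma \ref{lem_profile} with $m=k-1$ and a dilation, there is a profile $W$ supported in that ball with $\pm J(W)>0$. Define $W_i^\pm$ as a positive multiple of $W$, composed with the projection on the ball and extended by zero. Then (i) holds. By Lemma \ref{lem_prim}(i), the identity in (ii) holds with $g_i^\pm=\frac1kW_i^\pm\det(\nabla^2W_i^\pm|_{N_i})$. The mean of $g_i^\pm$ has the sign $\pm$, and we choose the multiple so that it equals $\pm1$.
\end{proof}

\medskip

\noindent The last lemma is the integration by parts. It plays the role of step 12 in the stage construction of \cite{CHIL}: the oscillation runs only along the directions assigned to $P$, and so every term of the result carries the factor $1/\lambda$.

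\begin{lemma}\label{lem_IBP}
Let $P\in\R^{d\times d}_\sym$ vanish on a subspace $N$. Let $g\in\CC^\infty(\T^d)$ have mean zero and be invariant under $N^\perp$, and set $Y\doteq\nabla\Delta^{-1}g$. Then, for every $c\in\CC^\infty(\T^d)$ and every integer $\lambda\geq1$:
$$\ddiv\big(c\,g(\lambda x)P\big)=\frac1\lambda\ddiv\Big(\sym\big(Y(\lambda x)\otimes P\nabla c\big)-\big\langle Y(\lambda x),\nabla c\big\rangle P\Big).$$
\end{lemma}
\begin{proof}
Let $Z(x)=Y(\lambda x)$. Then $\lambda\,c\,g(\lambda x)=\operatorname{div}(cZ)-\langle Z,\nabla c\rangle$. Each component $Z^l$ is invariant under $N^\perp$, so $\nabla Z^l\in N$ and $P\nabla Z^l=0$. Therefore:
$$\ddiv\big(\operatorname{div}(cZ)\,P\big)=\sum_{i,j,l}\partial_l\partial_j\big(P_{ij}\,\partial_i(cZ^l)\big)=\sum_{j,l}\partial_l\partial_j\big(Z^l(P\nabla c)_j\big),$$
and the right hand side equals $\ddiv\sym(Z\otimes P\nabla c)$.
\end{proof}

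\section{The stage construction and a proof of Theorem \ref{thm_stage}}\label{sec_stage}

Steps 1 and 2 replace the defect by a smooth combination of primitive defects. Step 3 adds all the oscillations, at one frequency. Steps 4--6 identify and estimate the new defect. Constants depend only on $F$ and $u$. To treat both assertions of the theorem at once, we set $E=\T^d$ unless we are in the case of the last assertion.

\medskip

\noindent{\bf Proof of Theorem \ref{thm_stage}.}

{\bf 1. (Mollification)} Let $\bar v\doteq v_\ell$. By Lemma \ref{lem_moll}:
\begin{equation}\label{vbar}
\begin{split}
&\|v-\bar v\|_0\leq CM\ell^2,\qquad\|v-\bar v\|_1\leq CM\ell,\\
&\|\nabla^{(2+s)}(u+\bar v)\|_0\leq CM\ell^{-s}\qquad\mbox{for }\;s=0\ldots3.
\end{split}
\end{equation}
Recall that $M\geq1$ and $\ell^2M^k=\delta$. By (\ref{diff}), we have $\FF(v)-\FF(\bar v)=\ddiv G$, where $G$ is supported in $E_\ell$ and:
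$$\|G\|_0\leq CM\ell^2\cdot M^{k-1}=C\delta.$$
Hence (\ref{sub}) becomes $\FF(\bar v)+\ddiv(R+G)=\ddiv A$. We mollify this identity and apply (\ref{S}) to $g=\FF(\bar v)$, obtaining:
\begin{equation}\label{Rbar}
\FF(\bar v)+\ddiv\bar R=\ddiv A_\ell,\qquad\mbox{where}\quad\bar R\doteq(R+G)_\ell+\mathcal{S}_\ell\FF(\bar v).
\end{equation}
From (\ref{vbar}) we get $\|\nabla^{(s)}\FF(\bar v)\|_0\leq CM^k\ell^{-s}$ for $s\leq3$. Lemma \ref{lem_moll} now yields:
\begin{equation}\label{Rbar_bd}
\|\nabla^{(s)}\bar R\|_0\leq C\delta\ell^{-s}\quad\mbox{ for }\;s=0\ldots3,\qquad\supp\bar R\subset E_{2\ell}.
\end{equation}

\medskip

{\bf 2. (The defect decomposition)} Denote $\bar\delta\doteq\Theta\delta$. Applying Lemma \ref{lem_tubes}(iii) to $\bar R$ and using (\ref{Rbar_bd}), we find functions $r_i$ supported in $E_{2\ell}$, with:
$$\ddiv\bar R=\ddiv\sum_{i=1}^Ir_iP_i,\qquad\|\nabla^{(s)}r_i\|_0\leq C_1\bar\delta\,\ell^{-s}\quad\mbox{ for }\;s=0,1,2.$$
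Let $\chi$ be the mollification, at scale $\ell$, of the characteristic function of $E_{3\ell}$. It equals $1$ on $E_{2\ell}$ and is supported in $E_{4\ell}$. Define the amplitudes:
$$a_i^+\doteq\chi\,\big(2C_1\bar\delta+r_i\big)^{1/k},\qquad a_i^-\doteq\chi\,\big(2C_1\bar\delta\big)^{1/k}.$$
The quantities under the roots lie between $C_1\bar\delta$ and $3C_1\bar\delta$, so the amplitudes are smooth and:
\begin{equation}\label{amp}
(a_i^+)^k-(a_i^-)^k=r_i,\qquad\|\nabla^{(s)}a_i^\pm\|_0\leq C\bar\delta^{1/k}\ell^{-s}\quad\mbox{ for }\;s=0,1,2.
\end{equation}

\medskip

{\bf 3. (Adding the oscillations)} Choose an integer $\lambda$ with $\sigma^{k/2}\leq\lambda\ell\leq2\sigma^{k/2}$, and set $\bar M\doteq(\bar\delta\lambda^2)^{1/k}$. Since $\delta=\ell^2M^k$, we have:
\begin{equation}\label{par}
\lambda\ell\geq\sigma,\qquad\frac{\bar M^k}{\lambda^2}=\bar\delta,\qquad\sigma M\leq\bar M\leq2\Theta\sigma M.
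\end{equation}
With the functions $W_i^\pm$ of Lemma \ref{lem_tubes}, we define:
$$\tilde v\doteq\bar v+w,\qquad w\doteq\lambda^{-2+2/k}\sum_{i,\pm}a_i^\pm(x)\,W_i^\pm(\lambda x).$$
It follows from (\ref{amp}) that:
\begin{equation}\label{w_bd}
\|\nabla^{(s)}w\|_0\leq C\bar M\lambda^{s-2}\quad\mbox{ for }\;s=0,1,2.
\end{equation}
By (\ref{par}), this gives $\|w\|_1\leq C\bar M/\lambda\leq C\Theta M\ell$ and $\|\nabla^2w\|_0\leq C\Theta\sigma M$. Together with (\ref{vbar}), we obtain (\ref{A1}) and (\ref{A2}).

\medskip

{\bf 4. (Interaction with the existing Hessian)} Let $H=\nabla^2(u+\bar v)$, so that $\|H\|_0\leq CM$. By (\ref{diff}):
\begin{equation}\label{def1}
\FF(\tilde v)-\FF(\bar v)=\ddiv\Big(\frac wk\,DF_k(\nabla^2w)+\EE_1\Big),
\end{equation}
where, as $DF_k$ is homogeneous of degree $k-1$:
$$\EE_1\doteq w\int_0^1\Big(DF(H+t\nabla^2w)-DF_k(t\nabla^2w)\Big)\,\mathrm{d}t.$$
The integrand is a polynomial of degree at most $k-1$ in $(H,\nabla^2w)$, and each of its monomials has degree at most $k-2$ in $\nabla^2w$. Since $1\leq M\leq\bar M$, it is bounded by $CM\bar M^{k-2}$. Hence, by (\ref{w_bd}) and (\ref{par}):
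\begin{equation}\label{E1}
\|\EE_1\|_0\leq C\frac{\bar M}{\lambda^2}\,M\bar M^{k-2}=C\bar\delta\,\frac{M}{\bar M}\leq C\frac{\bar\delta}{\sigma}.
\end{equation}

\medskip

{\bf 5. (The leading term)} Let:
$$X\doteq\lambda^{2/k}\sum_{i,\pm}a_i^\pm\,(\nabla^2W_i^\pm)(\lambda x).$$
Every term of $\nabla^2w-X$ has at least one derivative falling on an amplitude, so $\|\nabla^2w-X\|_0\leq C\bar M/(\lambda\ell)$. Also $\|X\|_0\leq C\bar M$. Therefore the field $\EE_2\doteq\frac wk\big(DF_k(\nabla^2w)-DF_k(X)\big)$ obeys:
\begin{equation}\label{E2}
\|\EE_2\|_0\leq C\frac{\bar M}{\lambda^2}\cdot\frac{\bar M^{k-1}}{\lambda\ell}\leq C\frac{\bar\delta}{\sigma}.
\end{equation}
The supports of the $W_i^\pm$ are disjoint, so at each point at most one summand of $w$ and $X$ is present, and it has the same index in both. The powers of $\lambda$ cancel, because $-2+\frac2k+\frac{2(k-1)}{k}=0$. Thus Lemma \ref{lem_tubes}(ii) and (\ref{amp}) give:
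\begin{equation}\label{def2}
\begin{split}
\frac wk\,DF_k(X)&=\sum_{i,\pm}(a_i^\pm)^k\,g_i^\pm(\lambda x)\,P_i\\
&=\sum_ir_iP_i+\sum_{i,\pm}(a_i^\pm)^k\,(g_i^\pm\mp1)(\lambda x)\,P_i.
\end{split}
\end{equation}
The first sum on the right has the same double divergence as $\bar R$. In the second, $g_i^\pm\mp1$ has mean zero and is invariant under $N_i^\perp$, while $P_i$ vanishes on $N_i$ by Lemma \ref{lem_prim}(ii). By Lemma \ref{lem_IBP}, the second sum has the same double divergence as a symmetric field $\EE_3$ supported in $E_{4\ell}$, with:
\begin{equation}\label{E3}
\|\EE_3\|_0\leq\frac C\lambda\sum_{i,\pm}\big\|\nabla(a_i^\pm)^k\big\|_0\leq C\frac{\bar\delta}{\lambda\ell}\leq C\frac{\bar\delta}{\sigma}.
\end{equation}

\medskip

{\bf 6. (End of proof)} Combining (\ref{def1}), (\ref{def2}) and (\ref{Rbar}), we arrive at:
$$\FF(\tilde v)=\FF(\bar v)+\ddiv\big(\bar R+\EE_1+\EE_2+\EE_3\big)=\ddiv\big(A_\ell+\EE_1+\EE_2+\EE_3\big).$$
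So $(\tilde v,\tilde R)$ is a subsolution for $A$, with:
$$\tilde R\doteq A-A_\ell-\EE_1-\EE_2-\EE_3.$$
The bound (\ref{A3}) follows from (\ref{E1}), (\ref{E2}), (\ref{E3}) and Lemma \ref{lem_moll}. Finally, $\bar v$, $w$ and the fields $\EE_j$ are supported in $E_{4\ell}$, which proves the last assertion. \qed

\section{The Nash-Kuiper scheme and proofs of Theorems \ref{th_final} and \ref{th_compact}}\label{sec_NK}

We iterate the stage on the torus, allowing the field $A$ to depend on the unknown. The parameters grow faster than geometrically, in order to absorb the logarithm $\Theta$.

\begin{theorem}\label{th_NK}
Let $F$ be admissible of degree $k$, let $\gamma,\alpha$ satisfy (\ref{range}), and let $u,v_0\in\CC^\infty(\T^d)$. Denote $\mathcal{B}=\{v\in\CC^1(\T^d);\;\|v-v_0\|_1\leq1\}$. Assume that $A:\mathcal{B}\to\CC^{0,\beta}(\T^d,\R^{d\times d}_\sym)$ satisfies, for some $C_A$ and all $v,v'\in\mathcal{B}$:
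\begin{equation}\label{AA}
\|A(v)\|_{0,\beta}\leq C_A,\qquad\|A(v)-A(v')\|_0\leq C_A\|v-v'\|_1.
\end{equation}
Then, for every $\epsilon>0$, there is $\tilde v\in\mathcal{B}\cap\CC^{1,\alpha}(\T^d)$ with:
$$\|\tilde v-v_0\|_{1,\gamma}\leq\epsilon,\qquad\FF(\tilde v)=\ddiv A(\tilde v).$$
If $F=\det$ and $A=0$, one can also ensure that $\supp\tilde v\subset(\supp v_0)_\epsilon$.
\end{theorem}
\begin{proof}
{\bf 1. (The parameters)} By (\ref{range}), we have $\alpha<(1-\alpha)\frac{k-1}{2}$ and $\gamma<(1-\gamma)\frac{k-2}{2}$. We may therefore fix $\theta\in(0,1)$ close to $1$, and then $b>1$ close to $1$, so that:
\begin{equation}\label{choice}
b\alpha<(1-\alpha)\frac{k-2+\theta}{2},\qquad b\gamma<(1-\gamma)\frac{k-2}{2},\qquad b\theta<\frac{1+\theta}{2}.
\end{equation}
By (\ref{diff}), the pair $(v_0,R_0)$ is a subsolution for $A(v_0)$, where:
$$R_0\doteq A(v_0)-v_0\int_0^1DF(\nabla^2u+t\nabla^2v_0)\,\mathrm{d}t.$$
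Let $\delta_0\doteq1+\|R_0\|_0$. For a large $M_0\geq3+\|\nabla^2v_0\|_0$, set:
$$M_q\doteq M_0^{\,b^q},\qquad\delta_q\doteq\delta_0\Big(\frac{M_0}{M_q}\Big)^\theta,\qquad\sigma_q\doteq\Big(\frac{M_{q+1}}{M_q}\Big)^{(1+\theta)/2}.$$
Let $\ell_q$ and $\Theta_q$ be the corresponding quantities in Theorem \ref{thm_stage}. In this proof, constants may depend on all the data and on $\theta,b$, but not on $q$ or $M_0$. We have:
\begin{equation}\label{ell}
\ell_q=\delta_0^{1/2}M_0^{\theta/2}M_q^{-(k+\theta)/2},\qquad M_q^{-(k+1)/2}\leq\ell_q\leq\delta_0^{1/2}M_q^{-k/2}.
\end{equation}
Thus $\ell_q\leq1$ and $\Theta_q\leq C\log M_q$, once $M_0$ is large. Directly from the definitions:
\begin{equation}\label{rat1}
\frac{\sigma_qM_q}{M_{q+1}}=\frac{\delta_q}{\sigma_q\delta_{q+1}}=M_q^{-(b-1)(1-\theta)/2}.
\end{equation}
Since $k\geq3$, both $\frac{k-2+\theta}{2}$ and $\frac{\beta(k+\theta)}{2}=\frac{k+\theta}{k+1}$ are at least $\frac{1+\theta}{2}$. As $\delta_{q+1}=\delta_0M_0^\theta M_q^{-b\theta}$ and $\delta_0M_0^\theta\geq1$, the first formula in (\ref{ell}) gives:
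\begin{equation}\label{rat2}
\frac{M_q\ell_q}{\delta_{q+1}}+\frac{\ell_q^\beta}{\delta_{q+1}}\leq2M_q^{\,b\theta-(1+\theta)/2}.
\end{equation}
The exponents on the right of (\ref{rat1}) and (\ref{rat2}) are negative.

\smallskip

{\bf 2. (The induction)} We construct $v_q\in\mathcal{B}$ and $R_q$ such that $(v_q,R_q)$ is a subsolution for $A(v_q)$, and:
\begin{equation}\label{ind}
\|\nabla^2v_q\|_0\leq M_q,\qquad\|R_q\|_0\leq\delta_q.
\end{equation}
This holds at $q=0$. Given $(v_q,R_q)$, apply Theorem \ref{thm_stage} with $A(v_q),\delta_q,M_q,\sigma_q$, and call its output $(v_{q+1},\tilde R)$. By (\ref{A1}) and (\ref{ell}):
\begin{equation}\label{inc}
\|v_{q+1}-v_q\|_1\leq C(\log M_q)M_q\ell_q\leq C(\log M_q)M_q^{-(k-2)/2}.
\end{equation}
The sum over $q$ of the right hand sides tends to $0$ as $M_0\to\infty$. Hence $v_{q+1}\in\mathcal{B}$ if $M_0$ is large. Then $(v_{q+1},R_{q+1})$ is a subsolution for $A(v_{q+1})$, where:
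$$R_{q+1}\doteq\tilde R+A(v_{q+1})-A(v_q).$$
From (\ref{A2}), (\ref{A3}), (\ref{AA}) and (\ref{inc}) we obtain:
$$\|\nabla^2v_{q+1}\|_0\leq C(\log M_q)\,\sigma_qM_q,\qquad\|R_{q+1}\|_0\leq C(\log M_q)\Big(\frac{\delta_q}{\sigma_q}+\ell_q^\beta+M_q\ell_q\Big).$$
In view of (\ref{rat1}) and (\ref{rat2}), these imply (\ref{ind}) at $q+1$, provided that $M_0$ exceeds a threshold independent of $q$.

\smallskip

{\bf 3. (Convergence)} We interpolate between (\ref{inc}) and $\|v_{q+1}-v_q\|_2\leq CM_q^b$. Using the two expressions for $\ell_q$ in (\ref{ell}) in turn, we get:
\begin{align*}
\|v_{q+1}-v_q\|_{1,\alpha}&\leq CM_0^{\theta/2}(\log M_q)\,M_q^{\,b\alpha-(1-\alpha)(k-2+\theta)/2},\\
\|v_{q+1}-v_q\|_{1,\gamma}&\leq C(\log M_q)\,M_q^{\,b\gamma-(1-\gamma)(k-2)/2}.
\end{align*}
By (\ref{choice}), both powers of $M_q$ are negative. The first bound shows that $v_q$ converges in $\CC^{1,\alpha}$ to some $\tilde v\in\mathcal{B}$. The second gives $\|\tilde v-v_0\|_{1,\gamma}\leq\epsilon$ for large $M_0$. Since $\alpha>1-2/k$, Lemma \ref{lem_weak}(ii) yields $\FF(v_q)\to\FF(\tilde v)$ in distributions. Also $R_q\to0$ and $A(v_q)\to A(\tilde v)$ uniformly, so $\FF(\tilde v)=\ddiv A(\tilde v)$.

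If $F=\det$ and $A=0$, then $\supp R_0\subset\supp v_0$. The $q$-th stage enlarges the supports by at most $4\ell_q$, and $\sum_q4\ell_q\leq\epsilon$ for large $M_0$.
\end{proof}

\medskip

\noindent We note one direct consequence, for $u=0$, $A=0$ and the operator $\det(\Id+\partial\bar\partial v)$. On the torus $\mathbb{C}^m/(\Z+i\Z)^m$ with $m\geq3$, the Calabi-Yau equation $\det(\Id+\partial\bar\partial v)=1$ has a $\CC^1$-dense set of $\CC^{1,\alpha}$ solutions, for every $\alpha\in\big(1-\frac2m,\frac{m-1}{m+1}\big)$. Its only smooth solutions are the constants.

\medskip

\noindent{\bf Proof of Theorem \ref{th_final}.} Translations and dilations preserve the hypotheses, so we may assume that $\bar\omega\subset(0,1)^d$ and view $\omega$ as a subset of $\T^d$. Take $u=0$, and let $v_0\in\CC^\infty(\T^d)$ agree with $v$ near $\bar\omega$. Fix $\psi\in\CC_c^\infty(\T^d\setminus\bar\omega)$ with $\int\psi=1$. For $v'\in\mathcal{B}$, define:
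$$h(v')\doteq\mathbf{1}_\omega\,f(x,v',\nabla v')-F(0),\qquad A(v')\doteq\Delta^{-1}\Big(h(v')-\psi\int_{\T^d}h(v')\Big)\,\Id.$$
By the assumptions on $f$, the map $h$ is bounded and Lipschitz from $\mathcal{B}$ to $L^p(\T^d)$. Since $p>1$ and $2-d/p=\beta\in(0,1)$, the Calder\'on-Zygmund and Morrey inequalities give (\ref{AA}). The function $\tilde v$ from Theorem \ref{th_NK} then satisfies, in $\omega$:
$$F(\nabla^2\tilde v)=F(0)+\ddiv A(\tilde v)=f(x,\tilde v,\nabla\tilde v).\eqno\qed$$

\medskip

\noindent{\bf Proof of Theorem \ref{th_compact}.} Again assume that $\bar\omega\subset(0,1)^d$, and replace $u$ by a smooth periodic function that agrees with it near $\bar\omega$. Decrease $\epsilon$ so that $(\supp\varphi)_\epsilon\subset\omega$, and apply Theorem \ref{th_NK} with $F=\det$, $A=0$ and $v_0=\varphi$. Let $v$ be the resulting function on $\omega$, extended by zero to $\R^d$. For the original $u$, the equation holds in $\omega$, and it holds trivially outside $\supp v$. By locality, it holds in $\R^d$. \qed

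\section{Rigidity and a proof of Theorem \ref{th_rigid}}\label{sec_rigid}

{\bf 1. (The degree formula)} Let $Q$ be an open cube with $\bar Q\subset\omega$. After a cut-off, we may apply Lemmas \ref{lem_moll} and \ref{lem_weak} near $\bar Q$. Let $U$ be a component of $\R^d\setminus\nabla v(\partial Q)$, and let $n_U\in\Z$ be the Brouwer degree of $\nabla v|_Q$ at points of $U$. Fix $\psi\in\CC_c^\infty(U)$. For small $\ell$, the function $\psi(\nabla v_\ell)$ vanishes near $\partial Q$, and the degree of $\nabla v_\ell|_Q$ equals $n_U$ on $\supp\psi$. Hence:
$$\int_Q\psi(\nabla v_\ell)\det\nabla^2v_\ell=n_U\int_U\psi.$$
The second derivatives of $\psi(\nabla v_\ell)$ are bounded by $C\ell^{\alpha-2}$. Thus (\ref{Gl}) with $k=d$ gives:
$$\Big|\int_Q\psi(\nabla v_\ell)\big(f-\det\nabla^2v_\ell\big)\Big|\leq C\ell^{\alpha-2}\,\ell^{d\alpha-d+2}=C\ell^{(d+1)\alpha-d}.$$
The last exponent is positive. Letting $\ell\to0$, we conclude that:
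\begin{equation}\label{deg}
\int_Q\psi(\nabla v)\,f=n_U\int_U\psi.
\end{equation}

\medskip

{\bf 2. (Proof of (\ref{area}))} Suppose that $U$ meets $\nabla v(Q)$, and take $\psi\geq0$ positive at a point of the intersection. Then the left hand side of (\ref{deg}) is positive, so $n_U\geq1$. Letting $\psi$ increase to $\mathbf{1}_U$, we obtain:
$$|U|\leq\int_{Q\cap(\nabla v)^{-1}(U)}f.$$
The set $\nabla v(\partial Q)$ has measure zero, since $\alpha>(d-1)/d$. Summing over the components that meet $\nabla v(Q)$ therefore gives $|\nabla v(\bar Q)|\leq\int_Qf$. Every open subset of $\omega$ is a countable union of non-overlapping closed cubes, so (\ref{area}) follows by outer regularity.

\medskip

{\bf 3. (The consequences)} Let $B=\bar B(x_0,\rho)\subset\omega$ and $t>0$. Suppose that $v$ differs from $t|x-x_0|^2$ by at most $t\rho^2/4$ on $B$. Then, for every $\xi$ with $|\xi|<t\rho/2$, the function $v-\langle\xi,\cdot\rangle$ attains its minimum over $B$ at an interior point. So $\nabla v(B)$ contains the open ball of radius $t\rho/2$ about the origin. For large $t$ this contradicts (\ref{area}), and hence the solutions are not dense in $\CC^0$.

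Finally, let $\omega=\R^d$ and $f=1$. Let $B$ be a closed ball about the origin whose interior contains the support of $v-|x|^2/2$. Let $K\subset B$ be the compact set of points at which the tangent plane of $v$ lies below the whole graph of $v$. For $\xi\in B$, the function $v-\langle\xi,\cdot\rangle$ has a global minimum point. This point belongs to $B$, because $\nabla v(x)=x$ outside $B$. Thus $B\subset\nabla v(K)$, and (\ref{area}) gives $|B|\leq|K|$. So $K=B$ and $v$ is convex on $B$.

By (\ref{area}), the Monge-Amp\`ere measure of $v$ in the interior of $B$ is at most the Lebesgue measure. Its total mass is at least $|B|$, so the two measures coincide. Thus $v$ and $|x|^2/2$ are convex Alexandrov solutions of $\det\nabla^2v=1$ in $B$ with the same boundary values. They are equal by the comparison principle, see \cite[Chapter 2]{Fig}. \qed

\begin{thebibliography}{99}

\bibitem{BJ} E.~Baer and D.~Jerison, {\em Optimal function spaces for continuity of the Hessian determinant as a distribution}, J. Funct. Anal. 269 (2015).

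\bibitem{BN} H.~Brezis and H.-M.~Nguyen, {\em The Jacobian determinant revisited}, Invent. Math. 185 (2011).

\bibitem{Caf} L.~Caffarelli, {\em A note on the degeneracy of convex solutions to Monge Amp\`ere equation}, Comm. Partial Differential Equations 18 (1993).

\bibitem{CHI} W.~Cao, J.~Hirsch and D.~Inauen, {\em $C^{1,1/3-}$ very weak solutions to the two dimensional Monge-Amp\`ere equation}, Calc. Var. Partial Differential Equations (2025).

\bibitem{CHI2} W.~Cao, J.~Hirsch and D.~Inauen, {\em A Nash-Kuiper theorem for isometric immersions beyond Borisov's exponent}, arXiv:2503.13867.

\bibitem{CHIL} W.~Cao, J.~Hirsch, D.~Inauen and M.~Lewicka, {\em Full flexibility of the Monge-Amp\`ere system in codimension $d_*-d+1$}, arXiv:2603.28909.

\bibitem{CS} W.~Cao and L.~Sz\'ekelyhidi Jr., {\em Very weak solutions to the two-dimensional Monge-Amp\`ere equation}, Sci. China Math. 62 (2019).

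\bibitem{CDS} S.~Conti, C.~De Lellis and L.~Sz\'ekelyhidi Jr., {\em $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings}, in: Nonlinear Partial Differential Equations, Abel Symp. 7, Springer (2012).

\bibitem{DS} S.~Daneri and L.~Sz\'ekelyhidi Jr., {\em Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 224 (2017).

\bibitem{Fig} A.~Figalli, {\em The Monge-Amp\`ere equation and its applications}, European Mathematical Society (2017).

\bibitem{HMS} P.~Haj\l asz, J.~Mirra and A.~Schikorra, {\em H\"older continuous mappings, differential forms and the Heisenberg groups}, arXiv:2503.11506.

\bibitem{In} D.~Inauen, {\em Flexibility of codimension one $C^{1,\theta}$ isometric immersions}, arXiv:2603.08382.

\bibitem{IL} D.~Inauen and M.~Lewicka, {\em The Monge-Amp\`ere system in dimension two is fully flexible in codimension two}, preprint (2025).

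\bibitem{IL2} D.~Inauen and M.~Lewicka, {\em Flexibility for the Monge-Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds}, arXiv:2611.24712.

\bibitem{Lew} M.~Lewicka, {\em The Monge-Amp\`ere system: convex integration in arbitrary dimension and codimension}, SIAM J. Math. Anal. (2025).

\bibitem{LL} M.~Lewicka and H.~Li, {\em Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films}, arXiv:2607.15838.

\bibitem{LP} M.~Lewicka and M.~R.~Pakzad, {\em Convex integration for the Monge-Amp\`ere equation in two dimensions}, Anal. PDE 10 (2017).

\bibitem{LS} S.~Li and A.~Schikorra, {\em $W^{s,n/s}$-maps with positive distributional Jacobians}, Potential Anal. 55 (2021).

\bibitem{LQ} T.~Li and G.~Qiu, {\em Very weak solutions of the Dirichlet problem for 2-Hessian equation}, preprint (2024).

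\bibitem{Urb} J.~Urbas, {\em Regularity of generalized solutions of Monge-Amp\`ere equations}, Math. Z. 197 (1988).

\end{thebibliography}

\end{document}
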